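# The hyperbolic Macdonald transform for all root systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the spectral problem at $|q|=1$ for the Macdonald operators of an arbitrary root system and for the five-parameter van Diejen operators of type $BC_n$. We construct a self-dual joint eigenfunction for all complex couplings, locate its poles, determine its $c$-function asymptotics, and prove the Plancherel theorem. Such results were known only in rank one and in type $A$.

## 1. Introduction

For $0<q<1$, Cherednik and Stokman constructed a self-dual, Weyl-invariant eigenfunction of the Macdonald–Koornwinder operators, and Stokman [S] found its $c$-function expansion. Such a function should be the kernel of a Fourier transform, but [S, §4] records that the Plancherel theory was known only in rank one.

The version of this problem in which position and spectrum both range over a Euclidean space, as for a noncompact symmetric space, occurs at $|q|=1$. It is the problem of diagonalizing the hyperbolic relativistic Calogero–Moser systems of Ruijsenaars and van Diejen [vD]. The convergent series of [S] are not available there. The best previous results are as follows.

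* **Rank one.** Ruijsenaars [R3] constructed the eigenfunction and proved duality, asymptotics and unitarity.
* **Type $A$.** Hallnäs and Ruijsenaars [HR] constructed the eigenfunctions and found their asymptotics. Belousov, Derkachov, Kharchev and Khoroshkin [BDKK] proved duality and unitarity. A second unitary regime is treated in [DKKSS, BK].
* **Special couplings.** For $t\in q^{\mathbb Z}$, Chalykh [Ch] constructed elementary eigenfunctions for all root systems.

The first two rest on explicit integral formulas. To my knowledge, no such theory existed for general couplings in any other type of rank at least two. The recent multivariate functions of [GL] diagonalize different operators.

We treat all root systems, without integral formulas. The lattice version of the problem, with $0<q<1$, is not considered here.

### Notation

Let $R$ be a reduced irreducible root system spanning an $n$-dimensional Euclidean space $V$. It has Weyl group $W$, simple roots $\alpha_i$, open dominant chamber $V_+$, coweight lattice $\Lambda$ and fundamental coweights $\varpi_i$. Extend the scalar product bilinearly to $V_{\mathbb C}$. Write $\alpha(x)=(\alpha,x)$ and $d(\xi)=\min_i\alpha_i(\xi)$.

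Fix $\omega_1,\omega_2>0$ and put $\omega=\omega_1+\omega_2$. Each root carries a set $H_\alpha$ of half-periods $h=h_1\omega_1+h_2\omega_2$ and couplings $g_{\alpha,h}\in\mathbb C$, depending only on the orbit of $\alpha$. Primes denote dual data. There are two cases.

* **Macdonald case.** $R$ is arbitrary, $H_\alpha=\{0\}$, $R'=R^\vee$ and $g'_{\alpha^\vee}=g_\alpha$.
* **Van Diejen case.** $R=R'=\{\pm\epsilon_i,\pm\epsilon_i\pm\epsilon_j\}$. Long roots have $H_\alpha=\{0\}$ and $g'_\alpha=g_\alpha$. Short roots have all four half-periods, $h_k\in\{0,\frac12\}$, and
$$g'_h=\tfrac12\sum_{\tilde h}(-1)^{4(h_1\tilde h_2+h_2\tilde h_1)}g_{\tilde h}.$$

The map $g\mapsto g'$ is an orthogonal involution fixing the vectors $(1-2h_1)_h$ and $(1-2h_2)_h$. It therefore commutes with the reflection $g^*_{\alpha,h}=\omega-2h-g_{\alpha,h}$.

Let $\Gamma_2$ be Barnes' double gamma function, so that $1/\Gamma_2$ is entire with zeros $-j\omega_1-l\omega_2$ $(j,l\ge0)$. The double sine function $S(z)=\Gamma_2(\omega-z)/\Gamma_2(z)$ is symmetric in $\omega_1,\omega_2$ and satisfies [R1]
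$$S(z)S(\omega-z)=1,\qquad \frac{S(z)}{S(z+\omega_1)}=2\sin\frac{\pi z}{\omega_2},\qquad S(2z)=\prod_{h_1,h_2\in\{0,1/2\}}S(z+h).$$
As $\operatorname{Im}z\to\pm\infty$ it is asymptotic to $\exp\big(\pm\pi i((z-\frac\omega2)^2+\mathrm{const})/2\omega_1\omega_2\big)$. Put
$$e(x,y)=\exp\Big(-\frac{2\pi i(x,y)}{\omega_1\omega_2}\Big),\qquad \rho=\frac12\sum_{\alpha>0}\sum_hg_{\alpha,h}\,\alpha,\qquad c_\alpha(z)=\prod_{h\in H_\alpha}\frac{S(z+h+g_{\alpha,h})}{S(z+h)},$$
$$c(x)=\prod_{\alpha>0}c_\alpha(\alpha(x)),\qquad \Delta(x)=\frac1{c(x)c(-x)},\qquad Z(x)=\prod_{\alpha\in R}\prod_h\frac1{\Gamma_2(\omega-h-g_{\alpha,h}+\alpha(x))}.$$
For bounded $\operatorname{Re}x$ and $d(\operatorname{Im}x)\to\infty$,
$$c(x)\sim\chi\, e(x,-\rho),\qquad \chi=\exp\frac{\pi i}{2\omega_1\omega_2}\sum_{\alpha>0,\,h}\Big((h+g_{\alpha,h}-\tfrac\omega2)^2-(h-\tfrac\omega2)^2\Big).\tag{1.1}$$
The constant $\chi$ is the same for $g$, $g'$ and $g^*$.

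For dominant $\lambda\in\Lambda$ and $k=1,2$, let $D^{(k)}_\lambda$ be the Macdonald or van Diejen operator with step $\omega_k$, recalled in §2. Put $m^{(k)}_\lambda(y)=\sum_{\nu\in W\lambda}e(\omega_k\nu,y)$. The spectral problem is
$$D^{(k)}_\lambda f=m^{(k)}_\lambda(y)f\qquad\text{for all }\lambda\text{ and }k=1,2.\tag{1.2}$$

### Results

**Theorem 1.** For all $\omega_1,\omega_2>0$ and all complex $g$ there is a meromorphic function $F(x,y)$ on $V_{\mathbb C}\times V_{\mathbb C}$ with the following properties.

(a) $Z(x)Z'(y)F(x,y)$ is entire in $(x,y,g)$ and jointly real-analytic in $(x,y,g,\omega_2)$.

(b) $F$ is $W$-invariant in each variable, solves (1.2) in $x$, and is self-dual: $F(x,y)=F'(y,x)$.

(c) Let $y\in iV$ be regular with $Z'(y)\ne0$. There is $\delta>0$ such that, for every $\varepsilon>0$, bounded $\operatorname{Re}x$ and large $d(\operatorname{Im}x)$,
$$F(x,y)=e(x,-\rho)\Big(\sum_{w\in W}c'(wy)\,e(x,wy)+O\big(e^{\varepsilon|x|-\delta d(\operatorname{Im}x)}\big)\Big).$$

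(d) For such $y$ and irrational $\omega_1/\omega_2$, the function $F(\cdot,y)$ is the only $W$-invariant meromorphic solution of (1.2) that is holomorphic for large $d(\operatorname{Im}x)$ and satisfies (c).

Normalize Lebesgue measure on $iV$ so that $e(x,y)$ is a unitary kernel. Let $\mathcal G$ be the set of couplings with $0<\operatorname{Re}(h+g_{\alpha,h})<\omega$ for all $\alpha,h$.

**Theorem 2.** Suppose that either

(I) $g$ is real and $g,g'\in\mathcal G$, or

(II) $\operatorname{Re}(h+g_{\alpha,h})=\omega/2$ for all $\alpha,h$.

Then
$$(\mathcal Ff)(x)=\int_{iV_+}F(x,y)f(y)\,|\Delta'(y)|\,dy$$
extends to a unitary operator $L^2(iV_+,|\Delta'|dy)\to L^2(iV_+,|\Delta|dx)$. Its inverse has kernel $\overline{F(x,y)}$. For real $g\in\mathcal G$, with no condition on $g'$, the map $\mathcal F$ is an isometry.

In the Macdonald case, (I) says $0<g_\alpha<\omega_1+\omega_2$. In both regimes it follows that the $D_\lambda^{(k)}$ are essentially self-adjoint on $\mathcal FC_c^\infty(iV_+)$. Their closures commute strongly and are diagonalized by $\mathcal F$.

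**Method.** On a dense set of real couplings we write $F$ as a $c$-function expansion in products of two of Chalykh's functions. Ruijsenaars [R2] used such a dense set in rank one. The main new step is to show that (1.2), on a tube domain with a suitable weight, is a holomorphic Fredholm problem. This lets us continue the elementary solutions to all parameters, although their degrees are unbounded.

## 2. The operators

We describe the family $k=1$ and drop the superscript. The other family is obtained by exchanging the indices $1$ and $2$.

Let $T_\nu f(x)=f(x+\omega_1\nu)$. The affine roots are the functions $a=\alpha+r\omega_1$ with $r\in h_1+\mathbb Z$ for some $h\in H_\alpha$. Taking products over these $h$, put
$$v_a(x)=\prod_h\frac{\sin\frac\pi{\omega_2}(a(x)+h_2\omega_2+g_{\alpha,h})}{\sin\frac\pi{\omega_2}(a(x)+h_2\omega_2)},\qquad k_a=\prod_he^{\pi ig_{\alpha,h}/\omega_2},\qquad G_a=v_a+(k_a-v_a)s_a,$$
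where $s_a$ is the reflection in $a=0$. Note that $v_a\to k_a$ exponentially as $\operatorname{Im}\alpha(x)\to-\infty$.

We use the following standard facts [M, Ch. 4; LS], with $q=e^{2\pi i\omega_1/\omega_2}$. The Cherednik–Noumi operators $Y^\nu$ form a representation of $\Lambda$. For dominant $\lambda$,
$$Y^\lambda=G_{a_1}\cdots G_{a_l}T_{-\lambda},\qquad \prod_jk_{a_j}=e(-\omega_1\lambda,\rho),\tag{2.1}$$
where the gradient $\alpha$ of each $a_j$ satisfies $(\alpha,\lambda)<0$. On $W$-invariant functions, $\sum_{\nu\in W\lambda}Y^{-\nu}$ acts as a $W$-equivariant difference operator $D_\lambda$. The map $m_\lambda\mapsto D_\lambda$ is an algebra homomorphism. Moreover:

**(M1)** $D_\lambda$ involves only shifts $T_\nu$ with $\nu\in\Lambda\cap\operatorname{conv}(W\lambda)$. Its coefficients are polynomials in the $v_a$ and $k_a^{\pm1}$. For $\nu\in W\lambda$ the coefficient is the following product of $v_a$'s:
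$$A_\nu(x)=\prod_{(\alpha,\nu)>0}\frac{c_\alpha(\alpha(x))}{c_\alpha(\alpha(x+\omega_1\nu))}.$$
The operator $\hat D_\lambda=c^{-1}D_\lambda c$ tends to $\sum_{\nu\in W\lambda}T_\nu$ as $d(\operatorname{Im}x)\to\infty$.

**(M2)** Let $\nu_0$ be the coroot of the highest root in the Macdonald case, and $\epsilon_1$ in the van Diejen case. Then
$$D_{\nu_0}=\sum_{\nu\in W\nu_0}A_\nu(T_\nu-1)+m_{\nu_0}(\rho).$$

We also need the familiar symmetry $t\leftrightarrow q/t$.

**Lemma 2.1.** $\hat D_\lambda$ is unchanged by $g\mapsto g^*$, and by $g\mapsto g+N\omega_2$ when $N$ and $N'$ are integral.

*Proof.* By continuity we may assume $\omega_1/\omega_2$ irrational. For generic $y$, a triangular recursion shows that $\hat D_{\nu_0}$ has exactly one eigenfunction $e(x,y)(1+\cdots)$, where the dots denote a formal power series in the $e^{2\pi i\alpha_i(x)/\omega_2}$. By commutativity and (M1), it is an eigenfunction of each $\hat D_\lambda$ with eigenvalue $m_\lambda(y)$. These series determine $\hat D_\lambda$, so it suffices to treat $\lambda=\nu_0$.

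The shift by $N\omega_2$ changes an even number of signs in each term, and so has no effect.

Under $g\mapsto g^*$ the function $c_\alpha(z)/c_\alpha(-z)$ is invariant. Hence so are the coefficients of the $T_\nu$, $\nu\neq0$, in $\hat D_{\nu_0}$. So is $v(z)v(-z-\omega_1)$, where $v(z)=c_\alpha(z)/c_\alpha(z+\omega_1)$.

The remaining coefficient $B=m_{\nu_0}(\rho)-\sum A_\nu$ is bounded away from its poles and tends to $0$ as $d(\operatorname{Im}x)\to\infty$. Its simple poles on the mirrors of $W\ltimes\omega_2\Lambda$ cancel by symmetry. Every other pole comes from a single $A_\nu$ and lies on $\beta(x)+\omega_1\in\omega_2\mathbb Z$, where $\beta=2\nu/(\nu,\nu)$.

On such a hyperplane the factors indexed by $\alpha$ and $\beta-\alpha$ combine to $v(z)v(-z-\omega_1)$. The residue of the last factor is proportional to $\sin\frac{\pi g_\beta}{\omega_2}\sin\frac{\pi(g_\beta-\omega_1)}{\omega_2}$ in the Macdonald case. In the van Diejen case it is proportional to $\prod_h\sin\frac\pi{\omega_2}(z+h+g_h)$, with $2z+\omega_1\in\omega_2\mathbb Z$. Both expressions are invariant. Thus $B(g)-B(g^*)$ is entire and bounded, and tends to $0$, so it vanishes. ∎

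## 3. A dense set of elementary solutions

Let $\omega_1/\omega_2$ be irrational. Suppose that $M=(M_{\alpha,h})$ and $M'$ consist of nonnegative integers. Then $c_1(x)=c(x;-M\omega_1)$ is a trigonometric polynomial.

We use Chalykh's theorem on Baker–Akhiezer functions [Ch; CE, §3]. The variables of [CE] are our $x/\omega_1$ and $y/\omega_1$, its base is $e^{-2\pi i\omega_1/\omega_2}$, and its labels are $M_{\alpha,h}-h_1$. The theorem gives a rational function $\Phi_1(x,y)$ of the $e^{2\pi i\alpha_i(x)/\omega_2}$ and $e^{2\pi i\alpha'_i(y)/\omega_2}$ with these properties.

* **(B1)** $b_1=c_1(x)c_1'(y)\Phi_1$ is a trigonometric polynomial. Also $\Phi_1$ is regular and equal to $1$ where all $e^{2\pi i\alpha_i(x)/\omega_2}$ vanish.
* **(B2)** $b_1(wx,wy)=b_1(x,y)$ and $\Phi_1(x,y)=\Phi_1'(y,x)$.
* **(B3)** $eb_1$ takes equal values at $x$ and $x-s\omega_1\alpha^\vee$ whenever $\alpha(x)=s\omega_1+t\omega_2$ with $(s,t)\in(h_1,h_2)+\mathbb Z^2$ and $|s|\le M_{\alpha,h}-h_1$.
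* **(B4)** For the coupling $-M\omega_1$ we have $\hat D^{(1)}_\lambda(e\Phi_1)=m^{(1)}_\lambda(y)\,e\Phi_1$.

In (B4), the case $\lambda=\nu_0$ implies the others, as in Lemma 2.1.

Call $(g,\omega_2)$ **elementary** if $\omega_1/\omega_2$ is irrational and $g=-M\omega_1+N\omega_2$, where $M,N$ have entries in $4\mathbb Z$ and $M,M',N,N'$ are positive. Elementary parameters are dense among all real ones, by Kronecker's theorem. In the van Diejen case, choose the entries with $h=0$ last and much larger than the others.

For elementary parameters put $\tilde N=N-1+2h_2$. Define $c_2=c(\cdot\,;-\tilde N\omega_2)$, $\Phi_2$ and $b_2$ as above, with the periods exchanged. Set
$$\psi(x,y)=\chi^{-1}c(x)c'(y)\,e(x,y)\,\Phi_1(x,y)\Phi_2(x,y),\qquad F(x,y)=\sum_{w\in W}\psi(x,wy).\tag{3.1}$$

**Proposition 3.1.** This function $F$ satisfies Theorem 1(b), and $ZZ'F$ is entire in $(x,y)$.

*Proof.* We have $g=-M\omega_1+N\omega_2$ and $g^*=-\tilde N\omega_2+(M+1-2h_1)\omega_1$. Also $\Phi_1$ is $\omega_2\Lambda$-periodic and $\Phi_2$ is $\omega_1\Lambda$-periodic in $x$. So Lemma 2.1 and (B4) give (1.2).

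The function $Q=c_1c_2/c$ equals $\prod_{\alpha>0}Q_\alpha(\alpha(x))$, where
$$Q_\alpha(z)=\prod_h\prod_{l=-\tilde N_{\alpha,h}}^{N_{\alpha,h}-1}2\sin\frac\pi{\omega_1}(z+h+l\omega_2).$$
Each $Q_\alpha$ is odd, so $Q$ is $W$-anti-invariant. The zeros of $Q_\alpha$ are simple. They are the points $s\omega_1+t\omega_2$ with $(s,t)\in(h_1,h_2)+\mathbb Z^2$ and $|t|\le\tilde N_{\alpha,h}-h_2$.

Now $\psi=\chi^{-1}eb_1b_2/(Q(x)Q'(y))$. By (B2) it is self-dual and satisfies $\psi(wx,wy)=\psi(x,y)$. This proves (b), and gives
$$\chi\, Q(x)Q'(y)F(x,y)=\sum_w\det(w)\,(eb_1b_2)(wx,y).$$

Suppose that $\alpha(x)=s\omega_1+t\omega_2$ is a zero of $Q_\alpha$ with $|s|\le M_{\alpha,h}-h_1$. Pass from $x$ to $s_\alpha x$ by subtracting first $s\omega_1\alpha^\vee$ and then $t\omega_2\alpha^\vee$. The first step preserves $eb_1$ by (B3). It preserves $b_2$, because $\Phi_2$ is periodic and an even number of sines in $c_2$ change sign. Likewise the second step preserves $eb_2$ and $b_1$. The same argument applies at each $wx$, so the alternating sum vanishes on this hyperplane.

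The remaining zeros have $|s|\ge M_{\alpha,h}-h_1+1$ and $|t|\le N_{\alpha,h}-1+h_2$. They therefore have the form $\pm(\omega-h-g_{\alpha,h}+j\omega_1+l\omega_2)$ with $j,l\ge0$, and are cancelled by $Z$. Duality handles the variable $y$. ∎

For $a\in C_c^\infty(iV_+)$ write $F_a(x)=\int F(x,y)a(y)\,dy$. The next proof adapts the time-dependent scattering method used in rank one in [R3].

**Proposition 3.2.** For elementary parameters with $g\in\mathcal G$,
$$\int_{iV_+}|F_a|^2\Delta\,dx=\int_{iV_+}|a|^2\,\frac{dy}{\Delta'}.\tag{3.2}$$

*Proof.* By symmetry between the two families we may assume $\omega_1<\omega_2$. By (B1), there is a finite expansion $c'(y)\Phi_1\Phi_2=\sum_jp_j(x)q_j(y)$ with the following properties. The $q_j$ are smooth at regular imaginary points, and $q_0=c'$. As $d(\operatorname{Im}x)\to\infty$, we have $p_0\to1$ and $p_j\to0$ for $j\neq0$. The $p_j$ are bounded on $iV_+$, since $c_1c_2$ has no zeros on $iV$. Then
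$$\frac{\chi F_a(x)}{c(x)}=\sum_{w,j}p_j(x)\int e(w^{-1}x,y)\,q_j(wy)\,a(y)\,dy.\tag{3.3}$$
The left side of (3.2) is the squared $L^2(iV_+)$-norm of (3.3).

*Symmetry of $D_{\nu_0}$.* Let $f_1=F_a$ and $f_2(x)=\overline{F_a(-\bar x)}$, so that $f_2=\bar f_1$ on $iV$. This conjugation commutes with $D_{\nu_0}$. For $\nu\in W\nu_0$,
$$\Delta(x)A_\nu(x)=\prod_{(\alpha,\nu)>0}\frac1{c_\alpha(\alpha(x+\omega_1\nu))}\prod_{(\alpha,\nu)\le0}\frac1{c_\alpha(\alpha(x))}=(\Delta A_{-\nu})(x+\omega_1\nu).$$
In $\int_{iV}\Delta A_\nu\,(T_\nu f_1)f_2\,dx$, move the contour through $iV-s\omega_1\nu$, $0\le s\le1$.

The argument $z$ of each $c_\alpha$ then has real part in $[0,2\omega_1]$, and in $[0,\omega_1]$ in the van Diejen case. There $1/c_\alpha$ is holomorphic, because $2\omega_1<\omega$ and $g\in\mathcal G$. The only poles of $T_\nu f_1$ or $f_2$ that are met lie at $z=\omega-h-g_{\alpha,h}+j\omega_1+l\omega_2$. They are cancelled by zeros of the corresponding $1/c_\alpha(z)$.

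The integrand decreases rapidly. This follows from (3.3) away from finitely many hyperplanes, and from the maximum principle near them. So the integral equals $\int_{iV}\Delta A_{-\nu}f_1T_{-\nu}f_2\,dx$. By (M2),
$$\int_{iV}(D_{\nu_0}f_1)f_2\,\Delta\,dx=\int_{iV}f_1(D_{\nu_0}f_2)\,\Delta\,dx.$$

*Computation of the norm.* Put $a_t=e^{-itm_{\nu_0}}a$. By the symmetry just proved, the norm of $F_{a_t}$ is independent of $t$.

The function $\eta\mapsto m_{\nu_0}(i\eta)$ is real, strictly convex and $W$-invariant. So its gradient maps $V_+$ into $V_+$. By nonstationary phase, as $t\to+\infty$ the Fourier integrals in (3.3) concentrate in $L^2$ on $w^{-1}x\in itK$, for a compact set $K\subset V_+$. On $iV_+$ only the term $w=1$, $j=0$ survives. Its norm tends to $\|c'a\|_{L^2}$. ∎

## 4. Estimates for arbitrary solutions

Fix $\omega_1$, and let $\theta=(y,g,\omega_2)$, where $\omega_2$ may now be complex. Fix $y_0\in iV_+$, a compact interval $I\subset(0,\infty)$, and a large closed polydisc $G$ of couplings centred at $0$. Let $\Theta$ be a small product neighbourhood of $\mathcal K=\{y_0\}\times G\times I$. Choose a regular dominant $\lambda_0\in\Lambda$ for which the numbers $(w\lambda_0,y_0)$ are distinct.

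Put $U_L=\{|\operatorname{Re}x|<L\}$ and $\langle x\rangle=\sum_{\alpha>0}|\alpha(\operatorname{Im}x)|$. Let $\mathcal B_L$ be the Banach space of Borel functions on $U_L$ with norm $\sup e^{-\varepsilon\langle x\rangle}|\varphi(x)|$. We choose, in this order, $L_0$ large, $L\gg L_0$, $\varepsilon>0$ small, and $\Theta$ small.

On tubes we replace $Z$ by the $W$-invariant function
$$z(x)=\prod_{\alpha\in R}\prod_h\Big[\cos(\tau\alpha(x))^{\pi g_{\alpha,h}/(2\tau\omega_1\omega_2)}\prod_{0\le j,l\le J}\tan\tau\big(\alpha(x)+\omega-h-g_{\alpha,h}+j\omega_1+l\omega_2\big)\Big].$$
For $J$ large and then $\tau>0$ small, $Z/z$ is holomorphic and nowhere zero on $U_{L+1}\times\Theta$.

A **solution** means a $W$-invariant meromorphic solution $f$ of (1.2) on $V_{\mathbb C}$. We always write
$$u=e(x,\rho)f,\qquad\varphi=zf.$$

The zeros and poles of $z$ and the $v_a$ lie on hyperplanes $\alpha(x)=\sigma$, with $\sigma$ affine in $\theta$. The formulas below involve finitely many translates of these functions, so only finitely many such hyperplanes matter in a given tube. Call $x$ **clear** if it keeps a fixed small distance from all of them. For $\theta$ near a given $\theta_0\in\mathcal K$, the set of clear points can be chosen independently of $\theta$.

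At clear points the functions $v_a$ and $T_\nu z/z$ are bounded above and below. If also $\operatorname{Im}x$ is within bounded distance of $V_+$, then $|z(x)|\asymp|e(x,\rho)|$.

Every point is the centre of a small circle of clear points. To see this, take a complex line in a fixed regular direction and choose among finitely many radii by the pigeonhole principle. Thus a holomorphic function is everywhere an average of its values at nearby clear points.

Finally, call $x$ **deep** if $d(\operatorname{Im}x)$ exceeds a large constant. Deep points of $U_{L+1}$ are clear. For real $\omega_2$, all deep points are clear.

**Lemma 4.1.**

(i) Let $f$ be $W$-invariant and meromorphic on $U_L$. Suppose it satisfies (1.2) for $\lambda=\varpi_1,\dots,\varpi_n$ on a nonempty open subset of $U_1$. Then it extends to a solution. Meromorphic families extend to meromorphic families, and the property that all poles lie on hyperplanes $\alpha(x)=\sigma$ is preserved.

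(ii) Near each $\theta_0\in\mathcal K$ there is a holomorphic family of operators $X_\theta:\mathcal B_{L_0}\to\mathcal B_L$ with $\varphi=X_\theta\varphi$ for every solution such that $Zf$ is entire. The value $(X_\theta\varphi)(x)$ is bounded by a constant times the supremum of $|\varphi|$ over points of $U_{L_0}$ at bounded distance from $x$.

(iii) Let $\omega_2$ be real. On each deep slice $\operatorname{Im}x=\xi$, the supremum of $|u|$ over any fixed tube is at most a constant times its supremum over $U_{L_0}$.

*Proof.* Let $\eta=\operatorname{Re}x$ satisfy $|\eta|\ge L_0-1$. By symmetry assume that $\eta$ is dominant. Choose $i$ with $\alpha_i(\eta)$ maximal, and put $\lambda=\varpi_i$ and $\eta_1=\eta-\omega_1\lambda$. Then $\eta_1$ is dominant and $\alpha_i(\eta_1)\gtrsim|\eta|$.

If $\nu\neq\lambda$ is a lattice point of $\operatorname{conv}(W\lambda)$, then $(\varpi_j,\lambda-\nu)\ge0$ for all $j$, with strict inequality for $j=i$. Hence
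$$|\eta|^2-|\eta_1+\omega_1\nu|^2\ge2\omega_1(\eta_1,\lambda-\nu)\gtrsim|\eta|.$$
Evaluate $D_\lambda f=m_\lambda f$ at $x-\omega_1\lambda$ and divide by $A_\lambda$. This expresses $f(x)$ through values at points with the same imaginary part, and with $|\operatorname{Re}x|$ smaller by at least a fixed $\delta>0$.

Iteration gives (iii). It also gives (i), the local extensions agreeing by the identity theorem. For (ii), precede each step by averaging $\varphi$ over a circle of clear points of radius less than $\min(1,\delta/2)$. ∎

For dominant $\lambda\ne0$ put
$$P_\lambda(T)=\prod_{\nu\in W\lambda}\big(T-e(\omega_1\nu,y)\big),\qquad d_\lambda(\xi)=\min_{(\alpha,\lambda)>0}\alpha(\xi).$$

**Lemma 4.2.** Every solution satisfies $P_\lambda(T_\lambda)u=\sum_\nu r_\nu T_\nu u$. The sum is finite and its coefficients are independent of $f$. At clear points with $d_\lambda(\operatorname{Im}x)\geq 0$, the $r_\nu$ are holomorphic in $\theta$ and are $O(e^{-\delta_0d_\lambda(\operatorname{Im}x)})$, with $\delta_0>0$ fixed. The same holds for the second family.

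*Proof.* Expand the identity $\prod_{\nu\in W\lambda}(Y^\lambda-Y^\nu)=0$ in elementary symmetric functions of the $Y^\nu$. This gives
$$\prod_{\nu\in W\lambda}\big(Y^\lambda-e(-\omega_1\nu,y)\big)f=0.$$
Insert (2.1) for each $Y^{j\lambda}$, writing $G_a=k_a+(k_a-v_a)(s_a-1)$. The products of the $k_a$ contribute $P_\lambda(T_\lambda)u$, up to a shift and a nonzero factor.

In every other term, the leftmost factor $k_a-v_a$ has a gradient with $(\alpha,\lambda)<0$. That factor is exponentially small, and the remaining factors are bounded. Since $f$ is $W$-invariant, the reflections acting on it can be replaced by translations. ∎

We need a lemma in one variable. Let $p>0$, $Tu(t)=u(t+p)$ and $P(T)=\prod_{j=1}^N(T-b_j)$ with $b_j\ne0$. An *exponent* is a number $\kappa$ with $P(e^{\kappa p})=0$. Its *rate* is $-\operatorname{Im}\kappa$. A real number is *noncritical* if it is not a rate.

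**Lemma 4.3.** Let $\mu$ be noncritical.

(i) For $r\ge1$ there are measures $\sigma_1,\sigma_2$ on the rectangle $|\operatorname{Re}t|\le Np/2$, $|\operatorname{Im}t|\le Nr$, with $\sigma_1$ supported on its left side, such that every holomorphic $u$ satisfies
$$u(0)=\int P(T)u\,d\sigma_1+\int u\,d\sigma_2.$$
They obey $\int e^{\mu\operatorname{Im}t}d|\sigma_1|\le C$ and $\int e^{\mu\operatorname{Im}t}d|\sigma_2|\le Ce^{-\delta r}$. The constants $C,\delta>0$ are independent of $r$ and depend on $\mu$ only modulo $2\pi/p$.

(ii) Suppose that the $b_j$ are distinct and $\mu'<\mu$ is noncritical. Let $u$ be holomorphic and $O(e^{\mu\operatorname{Im}t})$ on the half-strip $|\operatorname{Re}t|\le Np$, $\operatorname{Im}t\ge0$. Suppose that $|u|\le A$ on the bottom edge and $|P(T)u|\le Ae^{\mu'\operatorname{Im}t}$ on $\operatorname{Re}t=-p/2$. Then for $s\ge1$,
$$u(is)=\sum_{\mu'<-\operatorname{Im}\kappa<\mu}a_\kappa e^{i\kappa s}+O(Ae^{\mu's}),\qquad|a_\kappa|\le CA.$$
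Each $a_\kappa$ is an integral of $u$ over the bottom edge plus an integral of $P(T)u$ over $\operatorname{Re}t=-p/2$.

All kernels are locally holomorphic in the $b_j$, and all constants are locally uniform.

*Proof.* Let $N=1$. Take the exponent $\kappa$ with rate in $(\mu,\mu+2\pi/p)$, and put
$$K_\mu(t)=\frac{e^{-\kappa t}}{p\,(e^{2\pi it/p}-1)}.$$
Then $K_\mu(t+p)=K_\mu(t)/b_1$. On $|\operatorname{Re}t|\le p/2$, away from $0$, we have $|K_\mu(t)|e^{\mu\operatorname{Im}t}\le Ce^{-\delta|\operatorname{Im}t|}$. Cauchy's formula gives $u(0)=\oint K_\mu u\,dt$ around the rectangle. The vertical sides combine to $\int K_\mu(t+p)(T-b_1)u(t)\,dt$. This proves (i) for $N=1$, and iteration gives general $N$.

For (ii), Lagrange interpolation writes $u=\sum_ju_j$, where $u_j$ is a polynomial in $T$ applied to $u$ and $(T-b_j)u_j$ is a multiple of $P(T)u$. So we may assume $N=1$. Integrate $K_\mu(t-is)u(t)$ around the half-strip of width $p$, and combine the vertical sides. Then substitute $K_\mu=K_{\mu'}+p^{-1}\sum_\kappa e^{-\kappa t}$, where the sum is over exponents with rate in $(\mu',\mu)$. The sum gives the main terms, and $K_{\mu'}$ gives the remainder. ∎

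For $P=P_\lambda$, $p=\omega_1$ and $\theta\in\mathcal K$, the set of rates is $(2\pi/\omega_1)\mathbb Z$. The growth rate $\mu=\varepsilon\sum_{\alpha>0}(\alpha,\lambda)$ of our weight in the direction $i\lambda$ is therefore noncritical throughout $\Theta$.

**Proposition 4.4 (finite-dimensional reduction).** Each $\theta_0\in\mathcal K$ is the centre of a ball $\mathcal N$ carrying a holomorphic family of injective linear maps $J_\theta:\mathbb C^m\to\mathcal B_L$ with the following property. If $f$ is a solution at $\theta\in\mathcal N$ with $Zf$ entire and $\varphi\in\mathcal B_L$, then $\varphi$ lies in the image of $J_\theta$.

*Proof.* We first express $\varphi(x)$, for $x\in U_{L_0}$, through $\varphi|_{U_L}$. Take $r_1\gg r\gg1$.

If $|\operatorname{Im}x|\le r_1$, write $\varphi(x)$ as the convolution of $\varphi$ with a smooth radial bump. By Arzelà–Ascoli, this defines a compact operator.

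If $|\operatorname{Im}x|>r_1$, use $W$-invariance to make $\operatorname{Im}x$ dominant. Choose $i$ with $\alpha_i(\operatorname{Im}x)\gtrsim r_1$, and put $\lambda=\varpi_i$. Write $\varphi(x)$ as an average over nearby clear points $x_1$, and apply Lemma 4.3(i) to $t\mapsto u(x_1+t\lambda)$.

The whole rectangle consists of clear points. Indeed, roots orthogonal to $\lambda$ are constant on it, and all other roots have large imaginary part. On the rectangle, $e^{\varepsilon\langle x_1+t\lambda\rangle}\asymp e^{\varepsilon\langle x\rangle}e^{\mu\operatorname{Im}t}$, uniformly in $r$. Replace $P_\lambda(T_\lambda)u$ using Lemma 4.2, and rewrite $u$ in terms of $\varphi$. The resulting operator $\mathcal B_L\to\mathcal B_{L_0}$ has norm at most $Ce^{-\delta r}+C_re^{-\delta r_1}$, which is as small as we wish.

Compose with $X_\theta$. We obtain a holomorphic family $K_\theta$ on $\mathcal B_L$ with $K_\theta\varphi=\varphi$. The operator $K_{\theta_0}$ is the sum of a compact operator and one of norm at most $\frac12$. Thus $1-K_{\theta_0}$ is Fredholm of index zero.

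Choose a finite-rank operator $\Pi$ such that $1-K_\theta+\Pi$ is invertible near $\theta_0$. Then $\varphi=(1-K_\theta+\Pi)^{-1}\Pi\varphi$. Let $J_\theta$ be the restriction of this inverse to the range of $\Pi$. ∎

Next let $f$ be a solution with $\varphi\in\mathcal B_L$ holomorphic, and let $x\in U_{L_0}$ be deep. Lemmas 4.2 and 4.3(ii) give
$$u(x+is\lambda_0)=\sum_wa_w(x)\,e(is\lambda_0,wy)+O\big(\|\varphi\|e^{\varepsilon\langle x\rangle-\delta_1s}\big),\tag{4.1}$$
where $\delta_1=\min(\delta_0/2,\pi/\omega_1)$. In the integral for $a_w(x)$, replace $P_{\lambda_0}(T_{\lambda_0})u$ by $\sum r_\nu T_\nu u$. This exhibits $a_w(x)$ as a bounded linear functional of $\varphi$, defined on all of $\mathcal B_L$ and holomorphic in $\theta$.

**Proposition 4.5 (uniqueness).** Let $\omega_1/\omega_2$ be real and irrational, and let $y\in iV$ have distinct $(w\lambda_0,y)$. Let $f$ be a solution that is holomorphic at deep points. Fix a deep point $i\xi_0$ and put
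$$\mathcal M(s)=\sup\{|u(x)|:x\in U_{L_0},\ \operatorname{Im}x=\xi_0+s\lambda_0\}.$$
If $\mathcal M(s)\to0$ as $s\to\infty$, then $f=0$.

*Proof.* By Lemma 4.1(iii), $\mathcal M$ controls $u$ on all wider tubes. Suppose that $\mathcal M(s)=O(e^{\mu s})$. Increasing $\mu$ slightly, assume it is noncritical for both families. Choose $\mu'\in(\mu-\delta_0,\mu-\delta_0/2)$ noncritical for both.

Lemmas 4.2 and 4.3(ii) give two expansions of $u(x+is\lambda_0)$ modulo $O(e^{\mu's})$, one for each family. They must coincide. The rates of the first lie in $(2\pi/\omega_1)\mathbb Z$, and those of the second in $(2\pi/\omega_2)\mathbb Z$. So only rate $0$ can occur, and those terms vanish because $u\to0$. Thus $\mathcal M(s)=O(e^{\mu's})$. Repeating this, $\mathcal M$ decays faster than every exponential.

Now apply Lemmas 4.2 and 4.3(i) to the first family, with $\mu\in\pi/\omega_1+(2\pi/\omega_1)\mathbb Z$. There are $r$ and $s_0$, independent of $\mu$, such that
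$$e^{-\mu s}\mathcal M(s)\le\tfrac12\sup_{|s'-s|\le r}e^{-\mu s'}\mathcal M(s')\qquad(s\ge s_0).$$
The left side is bounded in $s$. It is therefore bounded by its supremum over $[s_0-r,s_0]$. For $\mu<0$ this gives $\mathcal M(s)\le Ce^{\mu(s-s_0)}$, with $C$ independent of $\mu$. Letting $\mu\to-\infty$ gives $\mathcal M(s)=0$ for $s>s_0$, so $f=0$. ∎

## 5. Proof of Theorem 1

Call a solution **admissible** if $Zf$ is entire, $\varphi\in\mathcal B_L$, and
$$a_w(x)=Z'(y)c'(wy)e(x,wy)\quad\text{for all }w\text{ and all deep }x\in U_{L_0}.\tag{5.1}$$
The right side is holomorphic on $\Theta$.

For elementary parameters and imaginary $y$, the function $Z'(y)F(\cdot,y)$ from (3.1) is admissible. Indeed, by (1.1) and (B1) it has the required asymptotics, and $\varphi$ is bounded away from finitely many hyperplanes. By the maximum principle, $\varphi$ is bounded on $U_L$.

Call $\theta\in\Theta$ **good** if $y\in iV$ and $\omega_1/\omega_2$ is real and irrational.

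**Step 1: meromorphic continuation.** Let $\mathcal N$ be as in Proposition 4.4. Suppose that admissible solutions exist on a uniqueness set in $\mathcal N$, meaning a set on which no nonzero holomorphic function vanishes. If the centre of $\mathcal N$ has real $g$, the elementary parameters provide such a set.

Impose the following conditions on $v\in\mathbb C^m$, where $\varphi=J_\theta v$:

* $\varphi$ is holomorphic and $W$-invariant;
* $\varphi/z$ satisfies (1.2), for the $\varpi_i$, on a fixed open set of clear points in $U_1$;
* (5.1) holds.

The first condition defines a closed subspace of $\mathcal B_L$. So together these conditions form a family of inhomogeneous linear equations for $v$, with coefficients holomorphic on $\mathcal N$.

At a good point the homogeneous system has only the zero solution, by Lemma 4.1, (4.1) and Proposition 4.5. Hence, given a good point of $\mathcal N$, some $m$ of the equations have a determinant $\phi(\theta)$ that is nonzero there. Solve these equations by Cramer's rule. The result $v(\theta)$ satisfies all the other equations on the uniqueness set, off $\phi=0$. It therefore satisfies them identically.

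By Lemma 4.1(i), we obtain a meromorphic family $f_\theta$ of solutions on $V_{\mathbb C}$. The poles of $\phi Zf_\theta$ lie on a locally finite family of hypersurfaces $\alpha(x)=\sigma(\theta)$. A pole along one of them would be present on every slice $\theta=\mathrm{const}$ outside a proper analytic subset of $\mathcal N$. This is impossible, because $Zf_\theta$ is entire on a uniqueness set.

So $\phi Zf_\theta$ is holomorphic, and $f_\theta$ is the unique admissible solution wherever $\phi\neq0$. Since the good point was arbitrary, $Zf_\theta$ is holomorphic near every good point.

The hypothesis of this step now holds for every ball that overlaps $\mathcal N$, and the families agree on overlaps. Cover $\mathcal K$ by such balls and shrink $\Theta$. We obtain a meromorphic function $E(x,\theta)=Z(x)f_\theta(x)$ on $V_{\mathbb C}\times\Theta$. Its polar set is independent of $x$ and contains no good point. At elementary parameters, $E=ZZ'F$.

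**Step 2: there are no poles.** Apply Step 1 to the dual data, with a base point $x_0\in iV_+$. Near $\{x_0\}\times\mathcal K$ we have $E(x,y)=E'(y,x)$, since this holds at elementary parameters. Each local irreducible component of the polar set there is thus independent of both $x$ and $y$. It is a hypersurface in the variables $(g,\omega_2)$.

Consider such a component through a point of $\mathcal K$. If $\omega_2$ were nonconstant on it, the open mapping theorem would produce a good point on it. So it has the form $\omega_2=\omega^0$, with $\omega^0>0$.

Let $j\ge1$ be the order of the pole. The restriction of $(\omega_2-\omega^0)^jE$ to this hyperplane is a nonzero meromorphic function. Hence $(\omega_2-\omega^0)^jE$ is holomorphic and nonzero at some point of the hyperplane with $x,y\in iV_+$ and real $g\in\mathcal G$. Let $a$ be a narrow bump at this $y$, and let elementary parameters tend to $(g,\omega^0)$. The left side of (3.2) tends to infinity, while the right side stays bounded. This is a contradiction.

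After shrinking $\Theta$, the function $E$ is therefore holomorphic on $V_{\mathbb C}\times\Theta$. By the maximum principle in $\theta$, the norm $\|zf_\theta\|_{\mathcal B_L}$ is locally bounded across $\phi=0$. Equation (5.1) persists there by continuity.

**Step 3: extension to all $y$.** By duality, $E$ is holomorphic in $(x,y)$ on $(V_{\mathbb C}\times B)\cup(B'\times V_{\mathbb C})$, where $B,B'$ are fixed neighbourhoods of $y_0,x_0$. Cauchy's estimates bound its Taylor coefficients at $(x_0,y_0)$. For a fixed $r_0>0$ and every $r>0$,
$$|E_{jl}|\le C_r\min\big(r^{-|j|}r_0^{-|l|},\,r_0^{-|j|}r^{-|l|}\big)\le C_r(rr_0)^{-(|j|+|l|)/2},$$
locally uniformly in $(g,\omega_2)$. So $E$ is entire in $(x,y)$.

The function $E$ is determined by its values at elementary parameters, and so is independent of all choices. Define $F=E/(ZZ')$. Since $G$ and $I$ were arbitrary, (a) holds. Part (b) follows from Proposition 3.1 by density. Part (c) follows from (4.1) and (5.1), since $y_0$ was arbitrary and $L_0$, $1/\varepsilon$ may be taken arbitrarily large. Part (d) is Proposition 4.5. ∎

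We record a consequence. The function
$$\gamma(x)=\frac{c(x;g^*)}{c(x;g)}=\prod_{\alpha\in R}\prod_h\frac1{S(\alpha(x)+h+g_{\alpha,h})}$$
is $W$-invariant, and
$$F(x,y;g^*)=\gamma(x)\gamma'(y)F(x,y;g).\tag{5.2}$$
Indeed, both sides solve the same equations by Lemma 2.1. They have the same leading asymptotics by (1.1). Proposition 4.5 gives equality for irrational $\omega_1/\omega_2$, and continuity gives it in general.

## 6. Proof of Theorem 2

To pass to the limit in (3.2) we need decay of wave packets that is uniform in the parameters and valid up to the walls.

There are a finite set $\mathcal L\subset\Lambda$ of nonzero dominant vectors and a number $\delta_2>0$ such that every dominant $\xi\neq0$ can be written as
$$\xi=\xi_1+s\lambda,\quad\lambda\in\mathcal L,\quad s>0,\quad\xi_1\text{ dominant},\quad|\xi_1|\le\tfrac1{10}|\xi|,\quad d_\lambda(\xi_1)\ge\delta_2|\xi|.\tag{6.1}$$
To see this, let $\xi$ be a dominant unit vector. Approximate $0.95\,\xi$ by $s\lambda$, with $\lambda$ in the same open face of the chamber as $\xi$. The same $s$ and $\lambda$ work for nearby dominant unit vectors, and compactness applies. In (6.1) we automatically have $0.9|\xi|\le s|\lambda|\le|\xi|$.

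Let $\mathcal O$ be the set of $y\in iV_+$ such that, for each $\lambda\in\mathcal L$, the numbers $(\nu,y)$, $\nu\in W\lambda$, are distinct. It is the complement in $iV_+$ of finitely many hyperplanes.

**Proposition 6.1.** Let $a\in C_c^\infty(\mathcal O)$. Then $z(x)F_a(x)=O(|x|^{-j})$ on $iV$ for every $j$. The estimate is locally uniform in complex $g$ and real $\omega_2$, as long as $Z'$ has no zeros on the support of $a$.

*Proof.* By a partition of unity, assume that $a$ is supported near a point $y_0\in\mathcal O$. By Step 2, the function $\varphi(x,y)=z(x)F(x,y)$ is $O(e^{\varepsilon\langle x\rangle})$ on $U_L$, for $y$ in a complex neighbourhood of $y_0$. Here $L$ may be as large and $\varepsilon$ as small as we need. Put
$$\mathcal M(r,y)=1+\sup\{|\varphi(x,y)|:x\in U_{L_0},\ |\operatorname{Im}x|\le r\},\qquad\ell=\frac{2\pi}{\omega_1\omega_2}.$$

Let $x\in U_{L_0}$, with $\xi=\operatorname{Im}x$ dominant and $r=|\xi|$ large. Decompose $\xi$ as in (6.1). Write $\varphi(x,y)$ as an average over nearby clear points $x_1+is\lambda$. Apply Lemma 4.3(ii), with $\mu'=-\delta_1$, to $t\mapsto u(x_1+t\lambda)$. As in Proposition 4.4, the half-strip consists of clear points.

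On its bottom edge, $|u|\le C\mathcal M(r/5,y)$ by Lemma 4.1(ii). By Lemma 4.2,
$$|P_\lambda(T_\lambda)u|\le Ce^{(C\varepsilon-\delta_0\delta_2)r}e^{-\delta_1\operatorname{Im}t}\le Ce^{-\delta_1\operatorname{Im}t}.$$
Since $\mathcal M(r/5,y)\le Ce^{C\varepsilon r}$ and $s\gtrsim r$, we obtain, for small $\varepsilon$,
$$\varphi(x,y)=\sum_{\nu\in W\lambda}e^{\ell s(\nu,y)}B_\nu(y)+O(e^{-\delta r}),\qquad|B_\nu(y)|\le C\mathcal M(r/5,y).\tag{6.2}$$
The $B_\nu$ depend on $x$ and are holomorphic in $y$.

In particular, $\mathcal M(r,y)\le Ce^{\ell r|\operatorname{Re}y|}\mathcal M(r/5,y)$. Iteration gives, for a fixed $j_0$,
$$\mathcal M(r,y)\le Cr^{j_0}e^{\frac54\ell r|\operatorname{Re}y|}\qquad(r\ge1).$$
Let $H(y)=e^{\ell s(\nu,y)}B_\nu(y)$. For imaginary $y$ and $0\le t\le t_0$, with $t_0>0$ small and fixed,
$$|H(y-t\nu/|\nu|)|\le Cr^{j_0}e^{(-0.9+0.25)\ell rt}\le Cr^{j_0}e^{-\ell rt/2}.$$
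Put $I(t)=\int H(y-t\nu/|\nu|)\,a(y)\,dy$. By the Cauchy–Riemann equations and integration by parts, every derivative of $I$ obeys a bound of the same form. Taylor's formula at $t_0$, with integral remainder of order $j$, gives $I(0)=O(r^{j_0-j})$ for every $j$. Together with (6.2), this proves the proposition. ∎

*Proof of Theorem 2.* For $g\in\mathcal G$ we have $|\Delta|\le C|z|^2$ on $iV$, locally uniformly in the parameters. If $g$ is real or $g'\in\mathcal G$, then $Z'$ has no zeros on $iV_+$. For $a,b\in C_c^\infty(\mathcal O)$ consider the identity
$$\int_{iV_+}F_a(x;g)\,\overline{F_b(x;\bar g)}\,\Delta(x;g)\,dx=\int_{iV_+}\frac{a\bar b}{\Delta'}\,dy.\tag{6.3}$$
It holds for elementary parameters with $g\in\mathcal G$, by polarizing (3.2). By Proposition 6.1, both sides are continuous in $(g,\omega_2)$ and holomorphic in $g$.

By density, (6.3) holds for all real $g\in\mathcal G$ and all $\omega_2>0$. For such $g$ it says that $\mathcal F$ is isometric on the dense subspace $C_c^\infty(\mathcal O)$.

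By analytic continuation, (6.3) holds on the whole convex domain $\{g:g,g'\in\mathcal G\}$, which contains regime (II). In that regime $\bar g=g^*$. On $iV$ we have $|\gamma|=|\gamma'|=1$, $\Delta=\gamma|\Delta|$ and $\Delta'=\gamma'|\Delta'|$. Insert (5.2) into (6.3) and take $b=a/\gamma'$. This gives
$$\int_{iV_+}|F_a|^2|\Delta|\,dx=\int_{iV_+}|a|^2\,\frac{dy}{|\Delta'|},$$
so $\mathcal F$ is again an isometry.

Both regimes are preserved by duality, so the dual transform $\mathcal F'$ is also an isometry. Since $F(x,y)=F'(y,x)$, Fubini's theorem gives $\mathcal F^*f=\overline{\mathcal F'\bar f}$. Thus $\mathcal F$ and $\mathcal F^*$ are both isometries. Hence $\mathcal F$ is unitary, with the stated inverse. ∎

## References

[BDKK] N. Belousov, S. Derkachov, S. Kharchev, S. Khoroshkin, *Baxter operators in Ruijsenaars hyperbolic system II, III*, Ann. Henri Poincaré 25 (2024), 3259–3296 and 3297–3332.

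[BK] N. Belousov, S. Khoroshkin, *Ruijsenaars spectral transform*, arXiv:2411.19659.

[Ch] O. Chalykh, *Macdonald polynomials and algebraic integrability*, Adv. Math. 166 (2002), 193–259.

[CE] O. Chalykh, P. Etingof, *Orthogonality relations and Cherednik identities for multivariable Baker–Akhiezer functions*, Adv. Math. 238 (2013); arXiv:1111.0515.

[vD] J. F. van Diejen, *Integrability of difference Calogero–Moser systems*, J. Math. Phys. 35 (1994), 2983–3004.

[DKKSS] P. Di Francesco, R. Kedem, S. Khoroshkin, G. Schrader, A. Shapiro, *Ruijsenaars wavefunctions as modular group matrix coefficients*, arXiv:2402.14214.

[GL] W. Groenevelt, R. Ledoux, *Multivariate analogues of Ruijsenaars' hypergeometric function*, arXiv:2611.00445.

[HR] M. Hallnäs, S. Ruijsenaars, *Joint eigenfunctions for the relativistic Calogero–Moser Hamiltonians of hyperbolic type I–III*, arXiv:1206.3787, 1607.06672, 1905.12918.

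[LS] G. Letzter, J. V. Stokman, *Macdonald difference operators and Harish-Chandra series*, Proc. London Math. Soc. 97 (2008).

[M] I. G. Macdonald, *Affine Hecke Algebras and Orthogonal Polynomials*, Cambridge University Press, 2003.

[R1] S. Ruijsenaars, *First order analytic difference equations and integrable quantum systems*, J. Math. Phys. 38 (1997), 1069–1146.

[R2] S. Ruijsenaars, *Generalized Lamé functions II. Hyperbolic and trigonometric specializations*, J. Math. Phys. 40 (1999).

[R3] S. Ruijsenaars, *A generalized hypergeometric function*, parts I–III, Comm. Math. Phys. 206 (1999) and 243 (2003).

[S] J. V. Stokman, *The c-function expansion of a basic hypergeometric function associated to root systems*, Ann. of Math. 179 (2014), 253–299.
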